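# KPZ Lower Bounds on Sound Damping in the Classical XXZ Spin Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlinear fluctuating hydrodynamics (NFH) predicts that the classical easy-plane XXZ chain at low temperature has sound peaks with Kardar-Parisi-Zhang (KPZ) broadening. We prove the lower-bound half of this prediction for the unmodified Hamiltonian dynamics, without noise or any ergodic hypothesis. Sound waves exist down to wave numbers exponentially small in the inverse temperature. In a nonzero magnetic field their mean linewidth, averaged over wave numbers up to $k$, is at least $|G|k^{3/2}/10$, where $G$ is the self-coupling of the sound mode. Both the exponent and the dependence on $G$ are those of KPZ. We also prove power-law growth of the Green-Kubo sound damping over exponentially long times, and show that sound and heat cannot both spread diffusively, even at zero field. For Fermi-Pasta-Ulam chains the $k^{3/2}$ bound holds as $k\to0$ at every temperature.

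**Keywords:** Hydrodynamics · Dynamical correlations · Superdiffusion · Heisenberg spin chain

## 1 Introduction

In a one-dimensional Hamiltonian system that carries sound, thermal fluctuations are expected to damp a wave of wave number $k$ at a rate $|k|^{3/2}$ instead of $k^2$ [2,3]. Das et al. [1] argued that this also happens in the classical XXZ chain, although momentum is not conserved there. With easy-plane anisotropy and at low temperature, phase slips are rare, so the angle between neighboring spins acts as a third conserved field. They removed the slips by an infinite barrier, applied NFH, and compared with molecular dynamics. In a magnetic field the sound peaks were consistent with KPZ scaling. The heat peak looked diffusive, and the zero-field data were inconclusive.

Our aim is to derive anomalous broadening from the equations of motion, with phase slips included. The main step is an inequality between two quantities. One is an equal-time average that measures how the sound speed depends on the wave amplitude. The other is the first absolute moment of the dynamic structure factor about the sound frequency. No higher time correlation has to be estimated.

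Superdiffusion has been proved for several stochastic models. The diffusivity grows at least as $t^{1/4}$, in the sense of Laplace transforms, for a large class of lattice gases [6,7] and for a chain with exponential interactions and noise [9]. The sharp order $t^{1/3}$ is known in special cases such as asymmetric exclusion [8].

For deterministic dynamics, Prosen [10] and Doyon [11] bounded diffusion constants from below by projecting the current onto quadratic charges. Doyon also obtained the KPZ exponent as a bound, assuming a clustering property of dynamical three-point functions. Ampelogiannis and Doyon [12] made the diffusive bound rigorous for open quantum chains and left divergence open. See [4,5] for the present status of NFH.

We take from [10,11] the idea of testing the current against a nonlinear function of the mode. The clustering assumption is replaced by the classical contraction property of Dirichlet forms [13]. To our knowledge, this gives the first unconditional bound with the KPZ exponent for a nonintegrable Hamiltonian chain.

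## 2 The easy-plane chain and its sound mode

**Equations of motion** — Consider unit spins on $\mathbb Z$. Let $s_j=S^z_j$ and $f_j=(1-s_j^2)^{1/2}$, and let $r_j\in[-\pi,\pi]$ be the difference of the azimuthal angles at $j+1$ and $j$. The Hamiltonian is
$$H=-\sum_j\big(f_jf_{j+1}\cos r_j+\Delta s_js_{j+1}\big).$$
We fix $0\le\Delta<1$ and a field $|h|<2(1-\Delta)$, and set
$$\alpha=2(1-\Delta),\qquad m=h/\alpha,\qquad \gamma=1-m^2,\qquad u_j=s_j-m .$$
Up to a constant per site, $H-h\sum_js_j$ equals $\mathcal H=\sum_jb_j$, with bond energy
$$b_j=f_jf_{j+1}(1-\cos r_j)+\tfrac12(f_j-f_{j+1})^2+\tfrac\Delta2(u_j-u_{j+1})^2+\tfrac\alpha4(u_j^2+u_{j+1}^2).\tag{2.1}$$
Each field $g=s,r,b$ obeys $\dot g_j=J^g_j-J^g_{j+1}$, in the case of $r$ only between phase slips. The currents are
$$J^s_j=-\partial_{r_{j-1}}\mathcal H,\qquad J^r_j=-\partial_{s_j}\mathcal H,\qquad J^b_j=-\partial_{r_j}b_j\,\partial_{s_j}b_{j-1}-\partial_{s_j}b_j\,\partial_{r_{j-1}}b_{j-1}.\tag{2.2}$$
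Here $b$, $J^s$ and $J^b$ are polynomials in the spin components.

Averages $\langle\cdot\rangle$ refer to the infinite-volume Gibbs state with weight $e^{-\beta\mathcal H}\prod_jdr_jds_j$. Semicolons denote cumulants, and
$$\langle\!\langle A;A'\rangle\!\rangle=\sum_i\langle A_0;A'_i\rangle,\qquad \langle\!\langle A;A';A''\rangle\!\rangle=\sum_{i,j}\langle A_0;A'_i;A''_j\rangle,\qquad \|A\|^2=\langle\!\langle A;A\rangle\!\rangle .$$

**Phase slips** — Let $\Sigma_\delta$ be the set of bond states $(s,r,s')$ with $|r|\ge\pi-\delta$ or $\max(|s|,|s'|)\ge1-\delta$. A slip can occur only on $\Sigma_0$. Define
$$E_{\rm slip}=\inf\Big\{\sum_jb_j:\ (s_0,r_0,s_1)\in\Sigma_0\Big\},$$
which is positive by (2.1). At zero field,
$$E_{\rm slip}=2\sqrt{1-\Delta^2}.\tag{2.3}$$
For $\Delta=1/2$ this is $\sqrt3$, which explains the value $1.73$ found numerically in [1].

The proof of (2.3) is a Bogomolny-type argument. Put $\xi_j=-f_j$ for $j\le0$ and $\xi_j=f_j$ for $j\ge1$. If bond $0$ is in $\Sigma_0$, then $f_jf_{j+1}\cos r_j\le\xi_j\xi_{j+1}$ for all $j$. Since $(1-\xi_j\xi_{j+1})^2=(\xi_{j+1}-\xi_j)^2+s_j^2s_{j+1}^2$, Cauchy-Schwarz gives
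$$b_j\ge1-\xi_j\xi_{j+1}-\Delta s_js_{j+1}\ge\sqrt{1-\Delta^2}\,(\xi_{j+1}-\xi_j).$$
Finite energy forces $\xi_j\to\pm1$ as $j\to\pm\infty$, so the sum is at least $2\sqrt{1-\Delta^2}$. Equality holds for $r_j=0$ and $s_j=1/\cosh(\lambda j)$ with $\cosh\lambda=1/\Delta$, and for $s_j=\delta_{j0}$ if $\Delta=0$. Static profiles of this type are well known [14,15].

**A smooth phase field** — Fix any $0<E<E_{\rm slip}$ and choose $E_1\in(E,E_{\rm slip})$. There exist $\delta>0$ and $n_0$ such that
$$(s_0,r_0,s_1)\in\Sigma_\delta\quad\Longrightarrow\quad\sum_{|j|\le n_0}b_j\ge E_1 .\tag{2.4}$$
Otherwise compactness would yield a configuration with bond $0$ in $\Sigma_0$ and energy at most $E_1$.

From now on $\beta$ is sufficiently large. The letter $K$ and the symbol $O(\cdot)$ involve constants independent of $\beta$, wave number, position and time. We write $\mathcal N$ for any quantity that is $O(\beta^{-n}e^{-\beta E})$ for every $n$.

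Let $\chi$ be smooth, equal to $1$ for $|s|\le1-\delta$, and zero near $\pm1$. Let $\ell$ be smooth, odd and $2\pi$-periodic, with $\ell(r)=r$ for $|r|\le\pi-\delta$. Set
$$\rho_j=\chi(s_j)\chi(s_{j+1})\ell(r_j),\qquad J^\rho_j=\chi(s_j)J^r_j,\qquad \sigma^\rho_j=\dot\rho_j-J^\rho_j+J^\rho_{j+1}.$$
These are smooth functions of the spins. Unless bond $j$ is in $\Sigma_\delta$, an event of probability $\mathcal N$ (Appendix A), we have $\rho_j=r_j$ and $\sigma^\rho_j=0$. Only the observable has been smoothed; the dynamics is unchanged.

**Normal modes** — Let $\tilde s=s-\vartheta b$ with $\vartheta=\langle\!\langle s;b\rangle\!\rangle/\|b\|^2$. The right-moving sound mode and its speed are
$$\phi_j=\frac1{\sqrt2}\Big(\frac{\tilde s_j-\langle\tilde s_j\rangle}{\|\tilde s\|}-\frac{\rho_j}{\|\rho\|}\Big),\qquad c=\frac1{\beta\|\tilde s\|\,\|\rho\|}.\tag{2.5}$$
This is the speed given in [1], with $\rho$ in place of $r$. Let $J$ be the corresponding combination of currents, centered, and let $\hat J=J-c\phi$. Then
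$$\dot\phi_j+c(\phi_{j+1}-\phi_j)=\hat J_j-\hat J_{j+1}+\sigma_j,\qquad \sigma=-\frac{\sigma^\rho}{\sqrt2\,\|\rho\|}.\tag{2.6}$$
The heat mode is $(b-\langle b\rangle)/\|b\|$, with current $J^0=J^b/\|b\|$. Appendix B shows that these are indeed the normal modes:
$$\langle\!\langle\hat J;g\rangle\!\rangle=\mathcal N,\qquad\langle\!\langle J^0;g\rangle\!\rangle=\mathcal N\qquad(g=\rho,s,b).\tag{2.7}$$

Tilt the Gibbs state by $\exp(z\sum_j\phi_j)$. By (2.7), the coefficients of $z^2$ in the means of $\hat J$ and $J^0$ are the NFH couplings $G^+_{++}$ and $G^0_{++}$, up to terms $\mathcal N$. We denote them by
$$G=\tfrac12\langle\!\langle\hat J;\phi;\phi\rangle\!\rangle,\qquad G^0=\tfrac12\langle\!\langle J^0;\phi;\phi\rangle\!\rangle .$$
Appendix B also gives
$$c=\sqrt{\alpha\gamma}+O(\beta^{-1/2}),\qquad G=-\frac{3m}{\sqrt{8\gamma\beta}}+O(\beta^{-1}),\qquad G^0=\frac c2+O(\beta^{-1/2}).\tag{2.8}$$

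## 3 Results at low temperature

**Sound peak** — Let $C_{++}(j,t)=\langle\phi_j(t)\phi_0(0)\rangle$. The dynamic structure factor is the positive measure $S(k,d\omega)$ defined by
$$\hat C(k,t)=\sum_je^{-ikj}C_{++}(j,t)=\int e^{-i\omega t}S(k,d\omega).$$
Its total mass is $1+O(k^2)$. We measure the width of the peak in frequency and in space by
$$\Gamma(k)=\int|\omega-ck|\,S(k,d\omega),\qquad\bar\Gamma(k)=\frac1{2k}\int_{-k}^k\Gamma(q)\,dq,\qquad W(t)^2=\sum_j(j-ct)^2|C_{++}(j,t)| .$$
Normal damping corresponds to $\Gamma(k)=O(k^2\log(1/k))$ and $W(t)^2=O(t)$. The KPZ scaling form [1,3] gives $\Gamma(k)\propto|G||k|^{3/2}$ and $W(t)^2\propto(|G|t)^{4/3}$.

**Theorem 1.** *(a) For all $|k|\le\pi$,*
$$\int(\omega-ck)^2S(k,d\omega)\le K\big(k^2/\beta+k^4\big)+\mathcal N.\tag{3.1}$$

*(b) If $h\neq0$, then for $e^{-\beta E}\le k\le1/(K\beta)$,*
$$\bar\Gamma(k)\ge\tfrac1{10}\,|G|\,k^{3/2}.\tag{3.2}$$

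*(c) If $h\ne0$, then for $K\beta^2\le T\le e^{\beta E/2}$,*
$$\int_1^TW(t)^2\,\frac{dt}{t^2}\ge\tfrac1{12}\,|G|^{4/3}\,T^{1/3}.\tag{3.3}$$

By (a), the line is narrow compared with its frequency whenever $e^{-\beta E/2}\le|k|\ll1$, so sound propagates. Parts (b) and (c) match the KPZ prediction up to numerical factors.

**Green-Kubo integrals** — For $A=\hat J$ or $J^0$ define the running diffusivity and its logarithmic integral,
$$D_A(t)=\frac1{2t}\int_0^t\!\!\int_0^t\langle\!\langle A(t_1);A(t_2)\rangle\!\rangle\,dt_1dt_2,\qquad M_A(T)=\int_0^TD_A(t)\,\frac{dt}t .$$
A bounded diffusivity would give $M_A(T)=O(\log T)$.

**Theorem 2.** *(a) Let $h\ne0$ and fix an integer $N\ge4$. For $\beta^{4N}\le T\le e^{\beta E/2}$,*
$$M_{\hat J}(T)\ge T^{\frac14-\frac3{4N}}.\tag{3.4}$$

*(b) Allow $h=0$ as well, and fix $1<z\le2$. For $e^{-\beta E}\le q\le1/\beta$ and $T=q^{-(1+z)/2}$,*
$$\big(1+q^{-z}\bar\Gamma(q)\big)\,M_{J^0}(T)\ge K^{-1}\,T^{\frac{z-1}{z+1}}.\tag{3.5}$$

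Part (b) bears on the two cases simulated in [1].

**Case I** ($h\ne0$): If the sound linewidth has the KPZ order $q^{3/2}$, then $M_{J^0}$ grows at least as $T^{1/5}$. A KPZ sound peak is therefore incompatible with a bounded heat diffusivity in this time window.

**Case II** ($h=0$): If sound is normally damped, then $M_{J^0}$ grows at least as $T^{1/3}/\log T$. At least one of the two modes is anomalous.

## 4 Width of the sound peak

**Second moment** — By Appendix B, $\hat J$ is a lattice gradient plus a term of order $\beta^{-1/2}$, and its static structure factor is at most $K(k^2+1/\beta)$. That of $\sigma$ is $\mathcal N$. Taking structure factors in (2.6) gives
$$\int\big|{-i\omega}+c(e^{ik}-1)\big|^2S(k,d\omega)\le Kk^2(k^2+1/\beta)+\mathcal N .$$
Since $|e^{ik}-1-ik|\le k^2/2$, this proves (3.1).

**An inequality for stationary processes** — Let $X_t$ be a real stationary process, continuous in mean square, with spectral measure $\mu_X$. Because $\int_0^\infty(1-\cos\omega t)\,t^{-2}dt=\pi|\omega|/2$,
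$$\mathcal E(X):=\int|\omega|\,\mu_X(d\omega)=\frac1\pi\int_0^\infty\mathbb E(X_t-X_0)^2\,\frac{dt}{t^2}.\tag{4.1}$$
The last expression shows that $\mathcal E(\cos X)\le\mathcal E(X)$. Suppose $Y_t$ is jointly stationary with $X_t$ and differentiable in mean square. Cauchy-Schwarz for the cross-spectral measure of $Y$ and $\cos X$ then gives
$$\big|\mathbb E[\dot Y_0\cos X_0]\big|^2\le\mathcal E(Y)\,\mathcal E(\cos X)\le\mathcal E(Y)\,\mathcal E(X).\tag{4.2}$$
The left side is an equal-time average, and the right side involves only two-point functions.

**Wave packets** — Let $w,v$ be real Schwartz functions with $\int w^2=1$, whose Fourier transforms $\hat w(p)=\int e^{-ipx}w(x)dx$ and $\hat v$ are supported in $[-1,1]$. For small $k>0$ and $a\in\mathbb R$ put
$$w^a_j=\sqrt k\,w\big(k(j-a)\big),\qquad X^a(t)=\sum_jw^a_j\phi_j(t).$$
Define $v^a_j$ and $Y^a(t)$ in the same way from $v$. We need two static formulas, proved in Appendix C. For $A=\hat J$ or $J^0$, uniformly in $j$ and $a$,
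$$\langle A_j\cos X^a\rangle=-\frac{\langle\!\langle A;\phi;\phi\rangle\!\rangle}{2\sqrt e}\,(w^a_j)^2+O(k^{3/2})+k\mathcal N,\qquad\langle\sigma_j\cos X^a\rangle=k\mathcal N.\tag{4.3}$$

The proof of (3.2) has three steps.

(i) Let the packets move with the sound: $X_t=X^{a+ct}(t)$ and $Y_t=Y^{a+ct}(t)$. Take $a$ uniform in $[0,1]$ and independent of the spins. For given $a$, the law of the process started at time $t$ depends only on $a+ct$ modulo $1$. Hence $(X_t,Y_t)$ is stationary.

Poisson summation gives $\sum_jw_j^ae^{iqj}=k^{-1/2}\hat w(-q/k)e^{iqa}$ for $|q|\le\pi$. Therefore, for every $a$,
$$\langle X_tX_0\rangle=\int\frac{dq}{2\pi k}\,|\hat w(q/k)|^2\int e^{-i(\omega-cq)t}S(q,d\omega).$$
The same holds for $Y$, and so
$$\mathcal E(X)\le\pi^{-1}\sup|\hat w|^2\,\bar\Gamma(k),\qquad\mathcal E(Y)\le\pi^{-1}\sup|\hat v|^2\,\bar\Gamma(k).\tag{4.4}$$

(ii) By (2.6) and summation by parts,
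$$\dot Y_0=\sum_j(v^a_j-v^a_{j-1})\hat J_j+c\sum_j(v^a_j-v^a_{j-1}+\partial_av^a_j)\phi_j+\sum_jv^a_j\sigma_j.\tag{4.5}$$
The coefficients of the second sum have $\ell^2$ norm $O(k^2)$, so that sum is $O(k^2)$ in $L^2$. Moreover,
$$\sum_j|v^a_j|=O(k^{-1/2}),\qquad\sum_j|v^a_j-v^a_{j-1}|=O(k^{1/2}),$$
$$\sum_j(v^a_j-v^a_{j-1})(w^a_j)^2=k^{3/2}\!\int v'w^2+O(k^{5/2}).$$
Inserting (4.3),
$$\mathbb E[\dot Y_0\cos X_0]=-\frac{G\,k^{3/2}}{\sqrt e}\int v'w^2+O(k^2)+k^{1/2}\mathcal N.\tag{4.6}$$

(iii) Consider $\hat w=\sqrt\pi$ and $\hat v=-i\,\mathrm{sgn}\,p$ on $[-1,1]$. Then $\int w^2=1$ and
$$\int v'w^2=\frac1{2\pi}\int_{-1}^1|p|\,\frac{2-|p|}2\,dp=\frac1{3\pi}.$$
With these values, (4.2), (4.4) and (4.6) would give the coefficient $1/(3\sqrt{\pi e})$, which exceeds $1/9$. We fix smooth approximations of $\hat w,\hat v$ for which the coefficient still exceeds $1/9$, and obtain
$$\bar\Gamma(k)\ge\tfrac19|G|k^{3/2}-Kk^2-k^{1/2}\mathcal N.\tag{4.7}$$
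For $h\ne0$, $|G|$ is of order $\beta^{-1/2}$. In the stated range of $k$ the two errors total less than $|G|k^{3/2}/90$, which proves (3.2).

**Width in space** — As in (4.1), $\Gamma(q)=\frac2\pi\int_0^\infty d(q,t)\,t^{-2}dt$, where
$$d(q,t)=\int\big[1-\cos((\omega-cq)t)\big]S(q,d\omega)=\hat C(q,0)-\sum_j\cos\big(q(j-ct)\big)C_{++}(j,t).$$
By (3.1), $d(q,t)\le t^2(Kq^2+\mathcal N)$, which we use for $t\le1$. For $t\ge T$ we use $d(q,t)\le2+Kq^2$. In between, comparison with $q=0$ gives
$$d(q,t)\le Kq^2+t^2\mathcal N+\tfrac12q^2W(t)^2 .$$
Writing $I$ for the integral in (3.3), we conclude that
$$\bar\Gamma(k)\le\frac{k^2}{3\pi}I+\frac4{\pi T}+Kk^2+T\mathcal N .$$
Choose $k$ by $|G|k^{3/2}=20/T$. In the stated range of $T$, (3.2) applies and gives $\bar\Gamma(k)\ge2/T$, while $Kk^2+T\mathcal N\le1/(5T)$. Hence $k^2I/(3\pi)\ge1/(2T)$, that is,
$$I\ge\tfrac{3\pi}2\,20^{-4/3}|G|^{4/3}T^{1/3}.$$
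The numerical factor exceeds $1/12$. This completes the proof of Theorem 1.

## 5 Growth of the Green-Kubo integrals

**A slow observable** — We use the packets $X^a$ with $k=q$, where $e^{-\beta E}\le q\le1/\beta$, and set
$$F_j=\int_j^{j+1}\cos X^a\,da,\qquad\epsilon(t)^2=\big\langle\big(X^{a+ct}(t)-X^a(0)\big)^2\big\rangle .$$
By step (i) above and (3.1), $\epsilon(t)$ is independent of $a$ and at most $K\min(1,t)$. We claim that, for $A=\hat J$ or $J^0$ and each fixed $\eta\in(0,1/2]$,
$$\|F\|^2\le K/q,\qquad\|F(t)-F\|^2\le K\big(t\,\epsilon(t)^2+q^{-1}\epsilon(t)^{2-\eta}\big),\tag{5.1}$$
$$\langle\!\langle A;F\rangle\!\rangle=-\frac{\langle\!\langle A;\phi;\phi\rangle\!\rangle}{2\sqrt e}+O(q^{1/4}),\tag{5.2}$$
$$\langle\!\langle A;F\rangle\!\rangle^2\le KM_A(T)\Big(\frac1{qT}+\int_0^T\|F(t)-F\|^2\,\frac{dt}{t^2}\Big).\tag{5.3}$$

(i) Let $g^a=\cos X^{a+ct}(t)-\cos X^a(0)$. The sum of $F_j(t)-F_j$ over a long interval differs from the integral of $g^a$ over that interval by at most $2ct$. Hence
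$$\|F(t)-F\|^2\le\sup_a\int|\langle g^a;g^{a'}\rangle|\,da' .$$
The integrand is at most $\epsilon(t)^2$.

If $d=|a-a'|\ge K(t+1/q)$, it is also at most $K_n(qd)^{-n}$ for every $n$. To see this, discard from the packets in $g^a$ all terms with $|j-a|>d/6$, at an $L^2$ cost $K_n(qd)^{-n}$. Replace the remaining $\phi_j(t)$ by the approximants of range $d/6$ from Appendix A. This costs $K\beta q^{-1/2}e^{-d/6}$, which obeys the same bound because $\beta\le1/q\le d$. Do likewise for $g^{a'}$ and apply the mixing bound (A.3).

Integrating the smaller of the two bounds, with $2/n\le\eta$, gives the second inequality in (5.1). The same argument for $\cos X^a$ gives the first.

(ii) We have $\langle\!\langle A;F\rangle\!\rangle=\int_{\mathbb R}\langle A_0\cos X^a\rangle\,da$. For $|a|\le q^{-5/4}$ use (4.3), whose errors integrate to $O(q^{1/4})$. For larger $|a|$, truncation and mixing bound the integrand by $K_n(q|a|)^{-n}$. Since $\int(w_0^a)^2da=1$, this proves (5.2).

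(iii) By the same locality bounds, the summed time correlations of $A$ and $F$ form a continuous positive-definite matrix function. Let $\mu_A,\mu_F$ be the diagonal entries of its spectral measure. Then
$$M_A(T)=\int\mu_A(d\omega)\int_0^T\frac{1-\cos\omega t}{\omega^2t^2}\,dt\ge K^{-1}\!\int\min(T,1/|\omega|)\,\mu_A(d\omega).\tag{5.4}$$
Cauchy-Schwarz with the weight $|\omega|+1/T$ gives
$$\langle\!\langle A;F\rangle\!\rangle^2\le KM_A(T)\int(|\omega|+1/T)\,\mu_F(d\omega).$$
Rewrite $\int|\omega|\mu_F$ as in (4.1), and use $\|F(t)-F\|^2\le K/q$ for $t>T$. This proves (5.3).

**Heat current** — Let $T=q^{-(1+z)/2}$ and $2\eta=(z-1)/(z+1)$, so that $T^{2\eta}=qT$. Distinguishing whether or not $\epsilon(t)\ge T^{-2}$,
$$\epsilon(t)^{2-\eta}\le qT\,\epsilon(t)^2+\min(T^{-2},Kt)^{2-\eta}.$$
The last term, integrated against $dt/t^2$, is at most $K/T$. By (4.1) and (4.4), $\int_0^\infty\epsilon(t)^2t^{-2}dt\le K\bar\Gamma(q)$. The bracket in (5.3) is therefore at most
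$$K\Big(\frac1{qT}+T\bar\Gamma(q)\Big)=\frac K{qT}\big(1+q^{-z}\bar\Gamma(q)\big).$$
For $A=J^0$, the left side of (5.3) is bounded away from zero by (5.2) and (2.8). This proves (3.5).

**Sound current** — Write $T=L^{4N}$, so that $L\ge\beta$. Put $q=L^{-3N}$ and $\tau=L^{3N-1}$. Suppose that (3.4) fails, so that $M_{\hat J}(T)\le L^{N-3}$. We show that $F$ is then too slow for (5.3) to hold.

(i) We first pass from zero wave number to small wave numbers. Define
$$V_t(k)=\sum_j\int_0^t\!\!\int_0^t\cos\big[k(j-ct_1+ct_2)\big]\langle\hat J_j(t_1)\hat J_0(t_2)\rangle\,dt_1dt_2 .$$
This is the integral of $|\int_0^te^{-i(\omega-ck)t_1}dt_1|^2$ against the dynamic structure factor of $\hat J$. Thus $0\le V_t(k)\le Kt^2$, and $V_t(k)^{1/2}$ is subadditive in $t$. By (5.4), $V_t(0)\le KtL^{N-3}$ for $t\le T$.

For $1\le i\le3N$ let
$$B_i=\sup\{V_t(k):\ t\le L^i,\ |k|\le L^{-i-1}\}.$$
For $t\le L^i$, the light cone and mixing give $|\partial_k^{2n}V_t|\le K_nL^{i(2n+3)}$. Take $n=5N$. On $|k|\le L^{-i-1}$, the function $V_t$ then differs by $O(1)$ from its Taylor polynomial $P$, which is even and of degree less than $10N$.

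All norms on such polynomials are equivalent. Hence, for $|k|\le L^{-i-2}$,
$$|P(k)-P(0)|\le KL^{-2}(B_i+1),\qquad V_t(k)\le K\big(L^{N-3+i}+L^{-2}B_i\big).$$
Passing to times up to $L^{i+1}$ costs a factor $(L+1)^2$ by subadditivity, so $B_{i+1}\le K(L^{N-1+i}+B_i)$. Since $B_1\le KL^2$, induction gives $B_i\le KL^{N-2+i}$. Consequently
$$V_t(k)\le KL^{N-1}\min(t,t^2)\qquad(t\le\tau,\ |k|\le q).$$

(ii) Integrate the analogue of (4.5) for $X_t$ over time. Using $e^{-\beta E}\le T^{-2}$, we get for $t\le\tau$
$$\epsilon(t)^2\le Kq^2\sup_{|k|\le q}V_t(k)+Kt^2(q^4+T^{-2})\le KL^{-5N-1}\min(t,t^2).$$
With $\eta=2/(5N+1)$, (5.1) yields
$$q\|F(t)-F\|^2\le KL^{-5N}\min(t,t^{3/2})\qquad(t\le\tau).$$
For $t\ge\tau$, the triangle inequality gives $q\|F(t)-F\|^2\le KL^{-5N}t^2/\tau=KLt^2/T^2$.

(iii) The bracket in (5.3) is thus at most $KL/(qT)=KL^{1-N}$. By (5.2) and (2.8), the left side of (5.3) is at least $1/(K\beta)$. Hence $\beta^{-1}\le KL^{-2}\le K\beta^{-2}$, which is false for large $\beta$. This completes the proof of Theorem 2.

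## 6 Anharmonic chains

For the spin chain, the ranges of $k$ and $T$ are limited by phase slips. With three exact conservation laws there is no such limit.

Consider $H=\sum_j(p_j^2/2+U(r_j))$, where $r_j$ is now the stretch and $U$ is a polynomial of even degree at least two with positive leading coefficient. Take any solution that is stationary in space and time and whose equal-time law is a product Gibbs measure. Temperature and pressure are arbitrary. Let $\phi_j$ be the normalized sound mode of [3], with speed $c$, and define $\hat J$, $G$, $\bar\Gamma$ and $W$ as before. Bochner's theorem provides $S(k,d\omega)$ for almost every $k$.

**Theorem 3.** *For these chains,*
$$\liminf_{k\to0}k^{-3/2}\,\bar\Gamma(k)\ge\frac{|G|}9,\qquad\liminf_{T\to\infty}T^{-1/3}\!\int_1^TW(t)^2\,\frac{dt}{t^2}\ge\frac{|G|^{4/3}}{12}.$$

Indeed, (2.6) holds with $\sigma=0$, and $\langle\!\langle\hat J;\phi\rangle\!\rangle=0$. The $\phi_j$ are independent and have a finite exponential moment, and $\hat J_j$ is a polynomial in the variables of two sites. The tilted averages of Appendix C are then ratios of integrals over two sites, with denominator close to $1$. So they are bounded, and (4.3) holds for $A=\hat J$ with $\mathcal N=0$.

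Section 4 now applies, with $Kk^2$ on the right of (3.1). The Fourier series for $d(q,t)$ is needed only when $W(t)<\infty$, in which case it converges absolutely.

## 7 Conclusions

We have shown from the Hamiltonian dynamics that the low-temperature easy-plane chain carries sound, and that in a magnetic field its mean linewidth is at least of KPZ order. Table 1 compares the results with NFH.

**Table 1.** Predicted and proved behavior, in the ranges stated in the theorems.

| Model and regime | NFH prediction | Proved here |
|---|---|---|
| XXZ, low temperature | Sound peaks | Narrow line at $\omega=ck$ |
| XXZ, $h\ne0$ | Linewidth $\propto\lvert G\rvert k^{3/2}$ | $\bar\Gamma(k)\ge\lvert G\rvert k^{3/2}/10$ |
| XXZ, $h\ne0$ | Green-Kubo exponent $1/3$ for sound | Lower bound with any exponent below $1/4$ |
| XXZ, including $h=0$ | Lévy heat peak | Sound or heat is anomalous |
| Fermi-Pasta-Ulam chains | Linewidth $\propto\lvert G\rvert k^{3/2}$ | Matching lower bound as $k\to0$ |

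The bounds concern moments of the peaks, so they do not separate the core of a peak from its wings. We have not proved matching upper bounds or the KPZ and Lévy scaling functions. An upper bound would have to use nonintegrability, since integrable chains have the same static structure and can spread ballistically. We have also not computed the threshold in $\beta$, so we do not claim that the theorems cover the value $\beta=10$ simulated in [1].

## Appendix A: Clustering at low temperature

**Transfer operator** — By (2.1), $b_j$ is bounded above and below by positive multiples of $u_j^2+r_j^2+u_{j+1}^2$. Put $x_j=\sqrt\beta\,u_j$ and $y_j=\sqrt\beta\,r_j$. With $Z_j=(x_j,y_j,x_{j+1})$, we have on the whole domain $\beta b_j=b_j^\infty+O(\beta^{-1/2}|Z_j|^3)$, where
$$b_j^\infty=\tfrac\gamma2y_j^2+\tfrac12\big(\Delta+m^2/\gamma\big)(x_j-x_{j+1})^2+\tfrac\alpha4(x_j^2+x_{j+1}^2).\tag{A.1}$$
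Extend $e^{-\beta b}$ by zero outside the domain. Then
$$|e^{-\beta b}-e^{-b^\infty}|\le K\beta^{-1/2}e^{-|Z|^2/K}.$$
So the symmetric kernel $\int e^{-\beta b}dy$ converges to $\int e^{-b^\infty}dy$ in Hilbert-Schmidt norm on $L^2(\mathbb R)$, at rate $\beta^{-1/2}$.

The limiting kernel is strictly positive. By Jentzsch's theorem, its top eigenvalue is simple and exceeds the modulus of all others. For large $\beta$ the normalized transfer operator therefore has the form
$$\mathcal T=|\psi\rangle\langle\psi|+R,\qquad R\psi=0,\qquad\|R\|_{\rm op}\le\theta<1,$$
with $\theta$ independent of $\beta$. The eigenvalue, $\psi$ and $R$ all converge at rate $\beta^{-1/2}$.

**Cumulants** — Call an observable *tame* if it depends on a fixed number of bonds and is bounded by a $\beta$-independent polynomial in their variables $x,y$. Call it *rare* if, in addition, it vanishes unless a specified bond is in $\Sigma_\delta$.

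Let $\mathcal T[A]$ be the product of transfer operators over the support of $A$, with $A$ inserted. Its norm is $O(1)$ for tame $A$. For rare $A$ we enlarge the support to include the bonds in (2.4), and the norm is then $\mathcal N$.

For centered observables ordered along the chain and separated by $d$ and $d'$ bonds,
$$\langle A;A'\rangle=(\psi,\mathcal T[A]R^d\mathcal T[A']\psi),\qquad\langle A;A';A''\rangle=(\psi,\mathcal T[A]R^d\mathcal T[A']R^{d'}\mathcal T[A'']\psi).\tag{A.2}$$
Overlapping factors are merged into one insertion. Thus second and third cumulants of tame observables decay exponentially, uniformly in $\beta$. The prefactor is $\mathcal N$ if one of the observables is rare.

Also $\|R^d-R_\infty^d\|_{\rm op}\le Kd\,\theta^{d-1}\beta^{-1/2}$. Hence averages and summed cumulants of fixed polynomials in $x,y$ differ by $O(\beta^{-1/2})$ from their values in the Gaussian chain (A.1).

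Finally, $(s_j)$ is a reversible Markov chain whose transition operator is unitarily equivalent to $\mathcal T$. Given $s_j$, the bonds to its left and right are independent. So for arbitrary functions $A,A'$ of the bonds on opposite sides of a gap of length $d$,
$$|\langle A;A'\rangle|\le\theta^d\langle A^2\rangle^{1/2}\langle A'^2\rangle^{1/2}.\tag{A.3}$$

**Light cone** — We use the standard iteration argument, cf. [16]. In Cartesian components the equations of motion are Lipschitz and couple nearest neighbors. The distances $\delta_j$ between two solutions therefore satisfy
$$\delta_j(t)\le\delta_j(0)+K\int_0^t(\delta_{j-1}+\delta_j+\delta_{j+1})\,dt' .$$
By iteration, cutting the chain at distance $n$ from $j$ changes $\vec S_j(t)$ by at most $2(K|t|)^n/n!$. In particular, the infinite dynamics is the limit of finite ones and preserves the Gibbs state.

The observables $\phi,\hat J,J^0$ have Lipschitz constants $O(\beta)$. For $n\ge K(1+|t|)$, each of them at site $j$ and time $t$ thus lies within $K\beta e^{-n}$ of a function of the initial bonds within distance $n$ of $j$.

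## Appendix B: Coupling coefficients

**Susceptibilities** — In the Gaussian chain (A.1), the fields $x,y,b^\infty$ are mutually orthogonal, with squared norms $1/\alpha$, $1/\gamma$ and $1$. By Appendix A, $\vartheta=O(1)$ and, up to $O(\beta^{-1/2})$,
$$\beta\|\tilde s\|^2=1/\alpha,\qquad\beta\|\rho\|^2=1/\gamma,\qquad\beta\|b\|=1 .$$
This gives $c$ in (2.8). It also shows that $|\phi_j|\le K(1+\beta b_j)$, and that $\phi$ differs from $\phi^\infty=(\sqrt\alpha\,x-\sqrt\gamma\,y)/\sqrt2$ by $\beta^{-1/2}$ times a tame observable.

**Linearized currents** — We prove (2.7) by integration by parts, as in [1]. The cutoff $\chi$ removes the boundary terms at the poles.

(i) For $g=s$ or $b$,
$$\beta\langle J^\rho_0;g_j\rangle=-\langle\chi'(s_0);g_j\rangle-\langle\chi(s_0)\,\partial_{s_0}g_j\rangle .$$
Both $\chi'$ and $1-\chi$ are rare, and $\beta\langle\chi\,\partial_{s_0}\mathcal H\rangle=\langle\chi'\rangle$. Summing over $j$ gives $\langle\!\langle J^\rho;s\rangle\!\rangle=-\beta^{-1}+\mathcal N$ and $\langle\!\langle J^\rho;b\rangle\!\rangle=\mathcal N$.

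(ii) Stationarity gives
$$\langle J^\rho_j-J^\rho_{j+1}+\sigma^\rho_j;g_0\rangle+\langle\rho_j;J^g_0-J^g_1\rangle=0 .$$
Multiplying by $j$ and summing yields $\langle\!\langle J^g;\rho\rangle\!\rangle=\langle\!\langle J^\rho;g\rangle\!\rangle+\mathcal N$.

(iii) Under $r\to-r$, the observables $\rho,J^s,J^b$ are odd and $s,b,J^\rho$ are even. All other pairings of a current with a field therefore vanish. Substitution in (2.5) gives (2.7).

**Quadratic terms** — Expanding about the ground state,
$$\hat J=\text{const}+\Lambda+\beta^{-1/2}Q+\beta^{-1}A .$$
Here $\Lambda$ is linear and $Q$ is quadratic in $(x,y)$, both with bounded coefficients, and $A$ is tame. On constant configurations, (2.1) and (2.2) give, to second order,
$$J^s=-\gamma r+2mur,\qquad J^\rho=-\alpha u+mr^2,\qquad J^b=-\alpha\gamma ur,\qquad b=\tfrac12(\alpha u^2+\gamma r^2).$$
Up to coefficients $O(\beta^{-1/2})$, the restriction of $\Lambda$ to such configurations is
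$$\sqrt{\alpha/2}\,(-\gamma y-cx)+\sqrt{\gamma/2}\,(\alpha x+cy),$$
which vanishes for $c=\sqrt{\alpha\gamma}$. Hence $\Lambda$ is a lattice gradient plus $\beta^{-1/2}$ times a linear form with bounded coefficients. This gives the bound on the structure factor of $\hat J$ used in Section 4.

The gradient does not contribute to $G$. The remaining linear term contributes $O(\beta^{-1})$, because third cumulants of Gaussian variables vanish.

By Wick's rule, $\frac12\langle\!\langle Q;\phi^\infty;\phi^\infty\rangle\!\rangle$ in the Gaussian chain equals the value of $Q$ on the constant configuration $\bar x=(2\alpha)^{-1/2}$, $\bar y=-(2\gamma)^{-1/2}$. There the quadratic parts of $J^b$ and $b$ equal $\sqrt{\alpha\gamma}/2$ and $1/2$. So $J^b-cb$, and with it $\vartheta$, drops out at leading order, leaving
$$\sqrt\beta\,G=\sqrt{\alpha/2}\;2m\bar x\bar y-\sqrt{\gamma/2}\;m\bar y^2+O(\beta^{-1/2})=-\frac{3m}{\sqrt{8\gamma}}+O(\beta^{-1/2}).$$
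By (2.2), $J^b$ has no linear part. Thus $J^0$ is tame, and the same rule gives $G^0=\sqrt{\alpha\gamma}/2+O(\beta^{-1/2})$. This proves (2.8).

As a check, the right-moving characteristic speed of the zero-temperature Euler equations is $2sr+\sqrt{\alpha(1-s^2)}$, to first order in $r$. Half its derivative along $(\bar x,\bar y)/\sqrt\beta$ is again $-3m/\sqrt{8\gamma\beta}$. We have not used the closed formula for $G^+$ in Appendix A of [1], which contains only second cumulants and does not reproduce this limit.

## Appendix C: Static averages with a wave packet

**Complex tilts** — Let $\mathcal T_z=\mathcal T[e^{z\phi}]$. Since $|\phi|\le K(1+\beta b)$, we have $\|\mathcal T_z-\mathcal T\|_{\rm op}\le K|z|$ for complex $|z|\le z_0$, with $z_0$ independent of $\beta$.

Consider the cone of vectors $\kappa(\psi+\xi)$ with $\kappa\ne0$, $\xi\perp\psi$ and $\|\xi\|_{L^2}\le1/2$. The component of $\mathcal T_z(\psi+\xi)$ along $\psi$ has modulus at least $1-Kz_0$. Its orthogonal part has norm at most $\theta/2+Kz_0$. For small $z_0$, therefore, $\mathcal T_z$ and its transpose preserve the cone and reduce $|\kappa|$ by at most a factor $2$.

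Take finitely many nonzero $z_j$ with $|z_j|\le z_0$, and a tame $A$ supported on $n$ bonds. The transfer operators to the left and right of the support, applied to $\psi$, produce cone vectors with coefficients $\kappa_L,\kappa_R$. Hence
$$\big|\langle e^{\sum z_j\phi_j}\rangle\big|\ge\tfrac34\,2^{-n}|\kappa_L\kappa_R|,\qquad\big|\langle A\,e^{\sum z_j\phi_j}\rangle\big|\le K|\kappa_L\kappa_R| .$$
If $A$ is rare, (2.4) lets us replace the last $K$ by $\mathcal N$, once $z_0$ is so small that $(1-Kz_0)E_1>E$.

Now take $z_j=\zeta w_j^a$ and write $X=X^a$. The tilted average
$$\langle A\rangle_\zeta=\langle Ae^{\zeta X}\rangle/\langle e^{\zeta X}\rangle$$
is analytic for $|\zeta|<k^{-1/2}/K$. It is bounded there by $K$, and by $\mathcal N$ for rare $A$. The restriction to finitely many $z_j$ is removed by Hurwitz's theorem, since $w^a_j$ is summable and $\phi_j$ is bounded.

**Expansion** — We apply Cauchy's estimates for $|\zeta|\le1$.

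(i) We have
$$\partial_\zeta\log\langle e^{\zeta X}\rangle=\sum_jw^a_j\langle\phi_j\rangle_\zeta=\zeta\langle X^2\rangle+O(k^{1/2}),\qquad\langle X^2\rangle=1+O(k^2).$$
Hence $\langle e^{iX}\rangle=e^{-1/2}+O(k^{1/2})$. In particular, its imaginary part is $O(k^{1/2})$.

(ii) For the centered observables $A=\hat J$ and $J^0$,
$$\langle A_j\rangle_{\zeta=i}=i\langle A_j;X\rangle-\tfrac12\langle A_j;X;X\rangle+O(k^{3/2}).$$
Since $|w^a_l-w^a_j|\le Kk^{3/2}|l-j|$, the decay of cumulants and (2.7) give
$$\langle A_j;X\rangle=k^{1/2}\mathcal N+O(k^{3/2}),\qquad\langle A_j;X;X\rangle=\langle\!\langle A;\phi;\phi\rangle\!\rangle(w^a_j)^2+O(k^2).$$

(iii) The source $\sigma_j$ is $\sqrt\beta$ times a rare observable, and its mean vanishes by stationarity. Thus $\langle\sigma_j\rangle_{\zeta=i}=i\langle\sigma_j;X\rangle+k\mathcal N$, where $\langle\sigma_j;X\rangle=k^{1/2}\mathcal N$ is real.

Multiplying (ii) and (iii) by $\langle e^{iX}\rangle$ and taking real parts proves (4.3).
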